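# The Cauchy problem of Wheeler–Feynman electrodynamics in three dimensions: global existence, uniqueness and non-uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Wheeler–Feynman electrodynamics, point charges interact through half the sum of their advanced and retarded fields. We construct solutions in $\mathbb R^3$, for all times, with prescribed positions and velocities at one instant. For two charges of any signs and any subluminal velocities we prove existence and uniqueness above a threshold of angular momentum. This includes an open set of bound orbits. For any number of like charges we prove existence for all data of small energy, and uniqueness in the Newtonian limit. In contrast, we show that for three like charges the positions and velocities need not determine the motion, even when all speeds and potential energies are arbitrarily small.

## 1. Introduction

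### 1.1 The equations

Set the speed of light to $1$. Consider $N\ge2$ particles with masses $m_i>0$, charges $e_i\ne0$ and paths $x_i:\mathbb R\to\mathbb R^3$. Write
$$v_i=\dot x_i,\quad a_i=\ddot x_i,\quad \gamma_i=(1-|v_i|^2)^{-1/2},\quad r_{ij}=|x_i-x_j|,\quad d=\min_{i\ne j}r_{ij},\quad D=\max_{i\neq j} r_{ij}.$$
For an $N$-tuple $f$, put $|f|=\max_i|f_i|$ and $\|f\|_1=\int_{\mathbb R}|f|$.

The advanced ($\sigma=1$) and retarded ($\sigma=-1$) times $s=s_{ij}^\sigma(t)$ are defined by
$$s=t+\sigma R,\qquad R=|x_i(t)-x_j(s)|.$$
With $n=(x_i(t)-x_j(s))/R$, $w=v_j(s)$ and $b=a_j(s)$, the Liénard–Wiechert force of $j$ on $i$ is
$$F_{ij}^\sigma=e_ie_j\big(E-\sigma v_i\times(n\times E)\big),\qquad
E=\frac{(1-|w|^2)(n+\sigma w)}{R^2(1+\sigma n\cdot w)^3}+\frac{n\times((n+\sigma w)\times b)}{R(1+\sigma n\cdot w)^3}.\tag{1}$$
The Wheeler–Feynman, or Fokker–Schwarzschild–Tetrode, equations [19] are
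$$\frac{d}{dt}(m_i\gamma_iv_i)=\frac12\sum_{j\ne i}\sum_{\sigma=\pm1}F_{ij}^\sigma.\tag{WF}$$
They are neutral equations with unbounded, state-dependent delays and advances.

For $\kappa<1$ and $A<\infty$, let $\mathcal P(\kappa,A)$ be the set of $C^2$ paths with $|v|\le\kappa$ and $|a|\le A$ on $\mathbb R$. A *global solution* is a collision-free path in some $\mathcal P(\kappa,A)$ that satisfies (WF) for all $t\in\mathbb R$. Its *data* are $(x(0),v(0))$.

### 1.2 Previous results

Driver [8] asked when, if ever, the two-body problem has a unique solution. Bauer, Deckert and Dürr [2] pose the questions of whether solutions exist in general and which data determine them. Global existence is also stated as open in [5]. The best results known to me are the following.

* **Explicit solutions.** Schild [17] found circular orbits.
* **Two like charges on a line.** Here the acceleration term in (1) vanishes. Driver [8] proved existence and uniqueness for the symmetric motion of identical charges starting at rest far apart; see also [13]. Bauer [1] proved global existence for asymptotic data, and [3] gives a shorter proof. Deckert and Hinrichs [5] proved existence on a half-line.
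* **Three dimensions.** For smeared charges, [2] constructs solutions on bounded time intervals, with the motion outside the interval prescribed.
* **Persistence results.** Nondegenerate periodic orbits and hyperbolic orbits of ODEs persist under small functional perturbations motivated by electrodynamics [11]. These results concern particular orbits rather than the Cauchy problem.

For purely retarded interactions see [5, 7, 10, 20]. Bifurcations of collinear solutions at high speed were studied numerically in [15].

To my knowledge, global existence for (WF) was not known for any open set of data in three dimensions. I also know of no proved example of non-uniqueness for classical solutions.

### 1.3 Results

Except in Theorem 4, constants may depend on $N$, the masses and the charges.

**Theorem 1 (two bodies).** *Let $N=2$, with charges of any signs. For each $\kappa_0\in(0,1)$ there is $\kappa_1\in(\kappa_0,1)$ such that, for all $\kappa\in[\kappa_1,1)$ and $A\ge1$, there is $\ell_0$ with the following property. All data with*
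$$|v(0)|\le\kappa_0,\qquad \ell:=|(x_1-x_2)\times(v_1-v_2)|(0)\ge\ell_0$$
*have exactly one global solution in $\mathcal P(\kappa,A)$. It satisfies $r_{12}\ge\ell/C$.*

*Suppose also that $e_1e_2<0$ and $\sum_i\frac12m_i|v_i(0)|^2\le(1-\alpha)|e_1e_2|/r_{12}(0)$, where $\alpha\in(0,1)$. If $\ell$ is large enough in terms of $\alpha$, the motion is bound: $\sup_t r_{12}(t)\le Cr_{12}(0)/\alpha$.*

Let $H=\sum_i\frac12m_i|v_i|^2+\sum_{i<j}e_ie_j/r_{ij}$ be the Newtonian energy.

**Theorem 2 (like charges).** *Let $N\ge2$ and let all charges have the same sign. There is $\varepsilon_0>0$ such that all data with $H(0)\le\varepsilon_0^2$ have a global solution. It satisfies $H(t)\le CH(0)$, and its velocities converge as $t\to\pm\infty$.*

*If $N=2$, $\kappa\in[\frac12,1)$, $A\ge1$, and $\varepsilon_0$ is small in terms of $\kappa$ and $A$, this solution is unique in $\mathcal P(\kappa,A)$.*

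**Theorem 3 (existence and uniqueness for $N$ bodies).** *Fix distinct points $X_i$, vectors $V_i$, $\kappa\in[\frac12,1)$ and $A\ge1$. For all large $\lambda$ there is exactly one global solution in $\mathcal P(\kappa,A)$ in each of the following cases.*

*(a) The charges have the same sign, and the data are $(\lambda X,\lambda^{-1/2}V)$.*

*(b) The signs are arbitrary, $|V|<\kappa$, the $V_i$ are distinct, the free motion $X+tV$ has no collision, and the data are $(\lambda X,V)$.*

A path $Y$ solves the equations with speed of light $c$ exactly when $x(t)=c^2Y(t/c^3)$ solves (WF). So Theorems 1 and 3(a) give the following consequence. For two arbitrary charges, or $N$ like charges, every datum whose Coulomb orbit is collision-free has a unique global Wheeler–Feynman solution, in the rescaled class, once $c$ exceeds a critical value.

**Theorem 4 (non-uniqueness).** *For every $\varepsilon>0$ there are three positive charges of unit mass and two different global solutions with the same data. Both solutions satisfy $|v|\le\varepsilon$ and $e_ie_j/r_{ij}\le\varepsilon$ at all times.*

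The thresholds in Theorems 1–3 keep the particles many classical radii $|e_ie_j|/m_i$ apart. Closer encounters are not covered. In Theorem 4 the charges depend on $\varepsilon$, so it does not decide uniqueness for all data of Theorem 2 when $N\ge3$.

### 1.4 Method

The starting point is Haskovec's treatment of flocking with a finite speed of information [12]. There, a speed bound strictly below the signal speed makes the delay a Lipschitz functional of the trajectories. One can then work on sets of whole trajectories with Lipschitz bounds, and treat the delay as an integrable error in the instantaneous dynamics.

In [12] the speed bound comes from a maximum principle. Here it comes from conservation laws for two bodies, and from an interaction Morawetz inequality (see [4, 18]) for like charges. The conservation laws go back to [6, 19]; we prove the version we need. Weighted norms are a standard tool for uniqueness with small delays; compare [7, 8].

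Theorem 4 uses a self-consistent causal loop, in the spirit of the paradox of advanced action in [19] and the billiards of [9].

## 2. Light cones and force estimates

The following elementary facts have counterparts in [5, 12].

**Lemma 1.** *Let $x,\tilde x$ be $C^1$ paths with speeds at most $\kappa<1$.*

*(a) The time $s=s_{ij}^\sigma(t)$ exists and is unique, and $s_{ji}^{-\sigma}(s)=t$.*

*(b) For $\tau$ between $t$ and $s$, $(1-\kappa)R\le r_{ij}(\tau)\le(1+\kappa)R$.*

*(c) Where $r_{ij}>0$, $s$ is $C^1$ and*
$$s'=\frac{1+\sigma n\cdot v_i}{1+\sigma n\cdot w}\in\Big[\frac{1-\kappa}{1+\kappa},\frac{1+\kappa}{1-\kappa}\Big].$$

*(d) The corresponding time $\tilde s$ for $\tilde x$ satisfies*
$$(1-\kappa)|s-\tilde s|\le|x_i(t)-\tilde x_i(t)|+|x_j(s)-\tilde x_j(s)|.$$

*Proof.* The map $s\mapsto t+\sigma|x_i(t)-x_j(s)|$ is a $\kappa$-contraction. This gives (a) and (d). For (b), note that $|x_i(\tau)-x_i(t)|+|x_j(\tau)-x_j(s)|\le\kappa R$. Implicit differentiation gives (c). ∎

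Multiplying (WF) by $(m_i\gamma_i)^{-1}(\mathrm{Id}-v_iv_i^{T})$ puts it in the form $a=\mathcal A[x]$, where
$$\mathcal A_i[x]=\sum_{j\ne i}\sum_\sigma\frac{e_ie_j}{2m_i}\Big(\frac{P^\sigma(n,v_i,w)}{R^2}+\frac{Q^\sigma(n,v_i,w)\,b}{R}\Big).\tag{2}$$
The vector $P^\sigma$ and the matrix $Q^\sigma$ are smooth for subluminal velocities, and
$$P^\sigma(n,0,0)=n,\qquad Q^\sigma(n,0,0)b=n\times(n\times b).$$

Let $g_{ij}=|e_ie_j|/m_i$ and $|v|\le\kappa$. Lemma 1 gives, with $C=C(\kappa)$,
$$|\mathcal A_i[x]|\le C\sum_{j,\sigma}g_{ij}\Big(\frac1{r_{ij}^2}+\frac{|a_j(s)|}{r_{ij}}\Big).\tag{3}$$
Each $|F^\sigma_{ij}|/m_i$ is bounded by the corresponding summand. If $a$ is Lipschitz, then $\mathcal A[x]$ is locally Lipschitz where $d>0$, and almost everywhere there
$$\Big|\frac d{dt}\mathcal A_i[x]\Big|\le C\sum_{j,\sigma}g_{ij}\Big[\Big(\frac1{r_{ij}}+|a_i|+|a_j(s)|\Big)\Big(\frac1{r_{ij}^2}+\frac{|a_j(s)|}{r_{ij}}\Big)+\frac{|\dot a_j(s)|}{r_{ij}}\Big].\tag{4}$$
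Integrating (3) and changing variables by Lemma 1(c) gives
$$\|\mathcal A[x]\|_1\le C\sum_{i\ne j}g_{ij}\Big(\int r_{ij}^{-2}\,dt+\|a\|_1\sup r_{ij}^{-1}\Big).\tag{5}$$

**Fixed points.** Let $\mathcal X(A,A')$ be the set of $f:\mathbb R\to\mathbb R^{3N}$ with $|f|\le A$ and $\operatorname{Lip}f\le A'$. It is convex, and compact under locally uniform convergence. By Fatou's lemma, the same holds for a subset cut out by a bound on $\|f\|_1$. By the Schauder–Tychonoff theorem, a continuous self-map of a nonempty compact convex subset of a locally convex space has a fixed point.

In each application below, $f$ determines a path $x$ through an ODE, continuously in $C^2_{\rm loc}$. By Lemma 1(d), $\mathcal A[x](t)$ then depends continuously on $f$ whenever $d(t)>0$. Pointwise convergence in $\mathcal X(A,A')$ is locally uniform. So our maps are continuous once we know that they preserve the set in question.

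## 3. An exchange identity

Use the Minkowski product $\langle\cdot,\cdot\rangle$ of signature $(-,+,+,+)$. Put
$$z_i(t)=(t,x_i(t)),\qquad \mathsf p_i=m_i\gamma_i\dot z_i,\qquad \mathsf F_{ij}^\sigma=(v_i\cdot F^\sigma_{ij},F^\sigma_{ij}).$$
Then (WF) is equivalent to $\dot{\mathsf p}_i=\frac12\sum_{j,\sigma}\mathsf F^\sigma_{ij}$.

Consider a pair, labelled $1,2$. For independent variables $t,s$, set
$$Z=z_1(t)-z_2(s),\qquad \rho_1=\langle Z,\dot z_1(t)\rangle,\qquad\rho_2=\langle Z,\dot z_2(s)\rangle.$$
At $s=s_{12}^\sigma(t)$ we have $\rho_1=\sigma R(1+\sigma n\cdot v_1)$, $\rho_2=\sigma R(1+\sigma n\cdot w)$ and $s'=\rho_1/\rho_2$. At such points the covariant form of (1) (compare [14, §14.1]) reads
$$\begin{aligned}
\mathsf F_{12}^\sigma(t)&=\frac{\sigma e_1e_2}{\rho_2}\,\partial_s\frac{\langle\dot z_1,\dot z_2\rangle Z-\rho_1\dot z_2}{\rho_2},\\
\mathsf F_{21}^{-\sigma}(s)&=\frac{\sigma e_1e_2}{\rho_1}\,\partial_t\frac{\langle\dot z_1,\dot z_2\rangle Z-\rho_2\dot z_1}{\rho_1}.
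\end{aligned}\tag{6}$$
To check this, let $U=(U^0,\mathbf U)=\sigma\rho_2^{-1}\partial_s(\dot z_2/\rho_2)$. The first right side equals $e_1e_2(\langle\dot z_1,U\rangle Z-\rho_1U)$, and $-R(U^0n+\sigma\mathbf U)$ is the field $E$ in (1). The second formula follows by exchanging the labels.

Let $\xi(z)=\xi_0+\Omega z$ be a Killing field, so that $\Omega$ is antisymmetric for $\langle\cdot,\cdot\rangle$. Put $\xi_1=\xi(z_1(t))$ and $\xi_2=\xi(z_2(s))$. Then $\langle Z,\xi_1\rangle=\langle Z,\xi_2\rangle$. Define
$$\phi=\langle Z,\xi_1\rangle\langle\dot z_1,\dot z_2\rangle,\quad c_1=\langle\dot z_2,\xi_1\rangle,\quad c_2=\langle\dot z_1,\xi_2\rangle,\quad B_\xi=\frac{\phi-\rho_1c_1-\rho_2c_2}{\rho_1\rho_2}.$$
On the light cone, $|B_\xi|\le C(|\xi_1|+|\xi_2|)/R$.

**Lemma 2.** *For every path in $\mathcal P(\kappa,A)$, wherever $r_{12}(t)>0$ and with $s=s_{12}^\sigma(t)$,*
$$\langle\xi_1,\mathsf F_{12}^\sigma(t)\rangle+s'\,\langle\xi_2,\mathsf F_{21}^{-\sigma}(s)\rangle=\sigma e_1e_2\frac d{dt}B_\xi(t,s(t)).\tag{7}$$

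*Proof.* We have $\partial_t\rho_2+\partial_s\rho_1=0$. Antisymmetry of $\Omega$ gives $\partial_tc_1+\partial_sc_2=0$. Therefore
$$\rho_2\frac{dB_\xi}{dt}=\partial_t(\rho_2B_\xi)+\partial_s(\rho_1B_\xi)=\partial_t\frac{\phi-\rho_2c_2}{\rho_1}+\partial_s\frac{\phi-\rho_1c_1}{\rho_2}.$$
Multiply by $\sigma e_1e_2/\rho_2$ and use (6). ∎

**Lemma 3.** *Let $x\in\mathcal P(\kappa,A)$ be a global solution with $d\ge d_0\ge1$ on $[t_1,t_2]$. Then*
$$|v(t_2)-v(t_1)|\le C(\kappa,A)\big(d_0^{-1}+(t_2-t_1)d_0^{-2}\big).$$

*Proof.* By (3), $|a|\le C/d_0$ on $[t_1,t_2]$. For $t$ in this interval, the acceleration entering $F_{ji}^{-\sigma}(s_{ij}^\sigma(t))$ is $a_i(t)$, so this force is $O(d_0^{-2})$. Apply (7) with constant $\xi$. It shows that $F_{ij}^\sigma$ is $O(d_0^{-2})$ plus the derivative of a function of size $O(d_0^{-1})$. Now integrate (WF), and recall that velocity is a Lipschitz function of momentum. ∎

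## 4. A uniqueness criterion

**Proposition 4.** *Given $\kappa<1$ and $A,K\ge1$, there is $\Lambda$ with the following property. Let $x\in\mathcal P(\kappa,A)$ be a global solution such that*
$$\operatorname{Lip}a\le A,\qquad d\ge\Lambda,\qquad D\le Kd\quad\text{on }\mathbb R.$$
*Then $x$ is the only global solution in $\mathcal P(\kappa,A)$ with its data.*

No lower bound on distances is assumed for the competing solution.

*Proof.* Let $\tilde x\in\mathcal P(\kappa,A)$ be a global solution with the same data. Write $\delta x=x-\tilde x$, and similarly $\delta v$ and $\delta a$. The distance $d$ always refers to $x$. Constants depend on $\kappa,A,K$ but not on $\Lambda$.

Introduce the clock $\theta(t)=\int_0^t d(\tau)^{-1}d\tau$. Since $d$ is $2$-Lipschitz, $\theta$ is a bijection of $\mathbb R$ and
$$d(\tau)\le e^{2|\theta(\tau)-\theta(t)|}d(t).\tag{8}$$
Put
$$h=1+\frac K{1-\kappa},\qquad U(t)=\{\tau:|\theta(\tau)-\theta(t)|\le h\},\qquad I(T)=\{t:|\theta(t)|\le T\}.$$
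By Lemma 1(b), $d\ge(1-\kappa)R/K$ between $t$ and $s=s^\sigma_{ij}(t)$. Hence $|\theta(s)-\theta(t)|\le h-1$.

Estimate (3) gives $|a|\le C/d$. Inserting this back into (3) gains another factor $1/d$. The same two steps apply to (4). Thus
$$|a|+|\dot a|\le Cd^{-2}\quad\text{a.e.}\tag{9}$$

*Step 1: a local estimate.* Let $\varepsilon_1=(1-\kappa)/(4+4e^{2h})$, and suppose that $|\delta x|\le\varepsilon_1d$ on $U(t)$. Lemma 1(d) gives $|s-\tilde s|\le d(s)/4$, so $\tilde s\in U(t)$. On $U(t)$, the particles of $\tilde x$ are at least $d/2$ apart. Two applications of (3) give $|\tilde a(t)|\le Cd(t)^{-2}$, and so
$$d(t)|\delta a(t)|\le C/\Lambda.\tag{10}$$

Take suprema over $U(t)$. By Lemma 1(d) and (9),
$$|s-\tilde s|+|Rn-\tilde R\tilde n|\le C\sup|\delta x|,$$
$$|w-\tilde w|\le\sup|\delta v|+Cd^{-2}\sup|\delta x|,\qquad |b-\tilde b|\le\sup|\delta a|+Cd^{-2}\sup|\delta x|.$$
Subtracting the two equations $a=\mathcal A[x]$ and $\tilde a=\mathcal A[\tilde x]$ therefore gives
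$$d(t)|\delta a(t)|\le\frac C\Lambda\sup_{U(t)}\Delta,\qquad \Delta:=\frac{|\delta x|}d+|\delta v|+d|\delta a|.\tag{11}$$

*Step 2: closeness persists.* We claim that there is $\varepsilon_2\in(0,\varepsilon_1)$, independent of large $\Lambda$, with this property: if $|\delta x|/d+|\delta v|\le\varepsilon_2$ at $t_0$, then $|\delta x|\le\varepsilon_1d$ on $J=\{|\theta-\theta(t_0)|\le2h\}$.

On $J$, $d$ is comparable to $d(t_0)$, and $|J|\le Cd(t_0)$. Consider the maximal subinterval of $J$ containing $t_0$ on which $|\delta x|\le\varepsilon_1d$. Lemma 3 applies there to both solutions and gives $|\delta v|\le\varepsilon_2+C/\Lambda$. Hence $|\delta x|\le C(\varepsilon_2+1/\Lambda)d<\varepsilon_1d$, if $\varepsilon_2$ is small and $\Lambda$ is large. By continuity the subinterval is all of $J$.

*Step 3: conclusion.* Let $T\in[0,\infty]$ be maximal such that $|\delta x|/d+|\delta v|\le\varepsilon_2$ on $I(T)$. By Step 2, $|\delta x|\le\varepsilon_1d$ on $I(T+2h)$. So (10) and (11) hold on $I(T+h)$, and
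$$M:=\sup_{I(T+h)}e^{-3|\theta|}\,d\,|\delta a|<\infty.$$
Integrate twice from $t=0$, using $\theta$ as the variable and applying (8). On $I(T+h)$, both $|\delta v|$ and $|\delta x|/d$ are at most $\frac13Me^{3|\theta|}$. Hence $\Delta\le2Me^{3|\theta|}$ there.

Now use (11) on $I(T)$, and (10) on the rest of $I(T+h)$:
$$M\le\frac C\Lambda\max\{M,e^{-3T}\}.$$
For large $\Lambda$ this gives $M\le(C/\Lambda)e^{-3T}$. If $T$ were finite, we would have $\Delta\le2C/\Lambda<\varepsilon_2$ on $I(T)$, contradicting maximality. Thus $T=\infty$, $M=0$ and $x=\tilde x$. ∎

## 5. Proof of Theorem 1

Write $r=r_{12}$, $q=x_1-x_2$ and $\gamma(\kappa)=(1-\kappa^2)^{-1/2}$. Choose $\kappa_0<\kappa'<\kappa_1<1$ with
$$\min(m_1,m_2)\,\gamma(\kappa')>(m_1+m_2)\gamma(\kappa_0)+1.\tag{12}$$

**A truncated problem.** Take smooth cutoffs $\chi,\psi$ with values in $[0,1]$. Let $\chi=1$ on $[0,\kappa']$ and $\chi=0$ on $[\kappa_1,\infty)$. Let $\psi=0$ on $[0,\frac12]$ and $\psi=1$ on $[1,\infty)$.

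For $f\in\mathcal X(1,1)$, solve $a_i=\chi(|v_i|)f_i$ with the given data. Then $|v|\le\kappa_1$, $|a|\le1$ and $\operatorname{Lip}a\le C$. For $r_*\ge2$ set
$$\Phi(f)=\psi(r/r_*)\,\mathcal A[x],$$
understood as zero where $r\le r_*/2$. By (3) and (4), $|\Phi(f)|+\operatorname{Lip}\Phi(f)\le C/r_*$. Fix $r_*$ so large that this is at most $1$. The choice does not depend on $\ell$.

A fixed point of $\Phi$ gives a path on $\mathbb R$ with
$$a_i=\chi(|v_i|)\,\psi(r/r_*)\,\mathcal A_i[x].$$
By (3), $r|a|\le C$ everywhere. Applying (3) again, with Lemma 1(b), gives
$$|a|+|F_{ij}^\sigma|\le Cr^{-2}\quad\text{wherever }r>0.\tag{13}$$

Since $r(0)\ge\ell/2$, for large $\ell$ there is a maximal open interval $I\ni0$ on which $r>r_*$ and $|v|<\kappa'$. On $I$ the path solves (WF). We show that $I=\mathbb R$.

**Conservation laws.** For $t\in I$ and $s^\sigma=s_{12}^\sigma(t)$, define
$$J_\xi(t)=\sum_i\langle\xi(z_i(t)),\mathsf p_i(t)\rangle+\frac12\sum_\sigma\Big[\int_t^{s^\sigma}\langle\xi(z_2(\tau)),\mathsf F_{21}^{-\sigma}(\tau)\rangle\,d\tau-\sigma e_1e_2B_\xi(t,s^\sigma)\Big].\tag{14}$$
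By Lemma 1(b), $r>0$ on the intervals of integration. By (7) and $\langle\Omega\dot z_i,\mathsf p_i\rangle=0$,
$$\dot J_\xi=\sum_i\Big\langle\xi(z_i),\ \dot{\mathsf p}_i-\frac12\sum_{j\ne i,\,\sigma}\mathsf F_{ij}^\sigma\Big\rangle=0\quad\text{on }I.$$
This uses the equations only at time $t$. The advanced and retarded times need not lie in $I$.

By (13), the second sum in (14) is bounded by
$$C\big(|\xi(z_2(t))|/r(t)+|\Omega|\big).\tag{15}$$

Let $p_i=m_i\gamma_iv_i$. Translations, rotations and boosts give constants $\mathcal E,\Pi,L,G$. Their particle parts, coming from the first sum in (14), are respectively
$$\sum m_i\gamma_i,\qquad\sum p_i,\qquad\sum x_i\times p_i,\qquad\sum(m_i\gamma_ix_i-tp_i).$$
Since $J_\xi$ is linear in $\xi$, moving the origin to $(t_0,x_0)$ replaces $L$ by $L-x_0\times\Pi$ and $G$ by $G-\mathcal Ex_0+t_0\Pi$. So the Pauli–Lubański vector
$$W=\mathcal EL-G\times\Pi$$
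does not depend on the origin.

For $t\in I$, take $z_2(t)$ as origin. Then (15) gives
$$\begin{aligned}
\mathcal E&=\sum m_i\gamma_i+O(1/r),&\quad \Pi&=p_1+p_2+O(1/r),\\
L&=q\times p_1+O(1),& G&=m_1\gamma_1q+O(1).
\end{aligned}\tag{16}$$
Consequently
$$W=m_1m_2\gamma_1\gamma_2\;q\times(v_1-v_2)+O(1).$$
Compare time $t$ with time $0$. For large $\ell$ we obtain, throughout $I$,
$$2r\ge|q\times(v_1-v_2)|\ge\ell/C,\qquad\sum m_i\gamma_i\le(m_1+m_2)\gamma(\kappa_0)+C/\ell.$$
By (12), the strict inequalities defining $I$ would still hold at a finite endpoint. Hence $I=\mathbb R$.

We have a global solution with $a=f\in\mathcal X(1,1)$ and $r\ge\ell/C$. Proposition 4 with $K=1$ gives uniqueness.

**Bound orbits.** Let $r_0=r(0)$. By the additional hypothesis and (13), the speeds are $O(r_0^{-1/2})$ between the times $s_{12}^{\pm1}(0)$. Take $\xi=(-1,0,0,0)$ in (14) at $t=0$.

The integrands are $v_2\cdot F_{21}^{-\sigma}=O(r_0^{-5/2})$. At zero velocities $B_\xi=-\sigma/R$, so here $B_\xi=-\sigma/r_0+O(r_0^{-3/2})$. For large $\ell$ it follows that
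$$\mathcal E-m_1-m_2=\sum_i\tfrac12m_i|v_i(0)|^2+\frac{e_1e_2}{r_0}+O(r_0^{-3/2})\le-\frac{\alpha|e_1e_2|}{2r_0}.$$
On the other hand, (16) gives $\mathcal E-m_1-m_2\ge-C/r(t)$ for every $t$. Hence $r(t)\le Cr_0/\alpha$. ∎

## 6. Proofs of Theorems 2 and 3

Put $n_{ij}=(x_i-x_j)/r_{ij}$ and $n_{ii}=0$. The Coulomb acceleration is
$$\mathcal N_i(x)=m_i^{-1}\sum_{k\ne i}e_ie_k\,n_{ik}/r_{ik}^2.$$

**Lemma 5.** *Let the charges have the same sign and let $H(0)=\varepsilon^2$. Let $f$ be continuous with $\|f\|_1\le\varepsilon$. Then the solution of $a=\mathcal N(x)+f$ is global, and*
$$H\le C\varepsilon^2,\qquad|v|\le C\varepsilon,\qquad d^{-1}\le C\varepsilon^2,\qquad\int d^{-2}\,dt+\|a\|_1\le C\varepsilon.$$

*Proof.* We have $\dot H=\sum m_iv_i\cdot f_i$, so $|\frac d{dt}\sqrt H|\le C|f|$. This gives the first three bounds and global existence.

Let $S=\sum_{i<j}m_im_jr_{ij}$. Since $\ddot r_{ij}\ge n_{ij}\cdot(a_i-a_j)$,
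$$\ddot S\ge\sum_jm_j\sum_{i<k}\frac{e_ie_k}{r_{ik}^2}\,n_{ik}\cdot(n_{ij}-n_{kj})-C|f|.$$
Each scalar product is nonnegative, because the gradient of the convex function $y\mapsto|y-x_j|$ is monotone. It equals $1$ when $j\in\{i,k\}$. Therefore
$$\ddot S\ge C^{-1}d^{-2}-C|f|.\tag{17}$$
Integrating and using $|\dot S|\le C\varepsilon$ bounds $\int d^{-2}$. Finally, $|a|\le Cd^{-2}+|f|$. ∎

**Proof of Theorem 2.** Let $H(0)=\varepsilon^2$ and
$$\mathcal F=\{f\in\mathcal X(\tfrac12,\tfrac12):\|f\|_1\le\varepsilon\}.$$
For $f\in\mathcal F$, let $x$ be the path of Lemma 5 with the given data, and set
$$\Phi(f)=\mathcal A[x]-\mathcal N(x).$$
For small $\varepsilon$ we have $|v|\le\frac12$ and $a\in\mathcal X(1,1)$. So (3) and (4) give $|\Phi(f)|+\operatorname{Lip}\Phi(f)\le C\varepsilon^2$.

All speeds are $O(\varepsilon)$, so $|Rn-(x_i-x_j)|\le C\varepsilon R$. Hence
$$\big|P^\sigma(n,v_i,w)R^{-2}-n_{ij}r_{ij}^{-2}\big|\le C\varepsilon r_{ij}^{-2}.$$
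Treating the acceleration terms as in (5), we get
$$\|\Phi(f)\|_1\le C\varepsilon\int d^{-2}\,dt+C\varepsilon^2\|a\|_1\le C\varepsilon^2.\tag{18}$$
For small $\varepsilon$, $\Phi$ therefore maps $\mathcal F$ into itself. At a fixed point, $a=\mathcal A[x]$. The velocities converge because $\|a\|_1<\infty$. For $N=2$, uniqueness follows from Proposition 4 with $K=1$. ∎

**Proof of Theorem 3(a).** Here $H(0)$ is a constant multiple of $1/\lambda$. Theorem 2 gives a solution $x$ with $a\in\mathcal X(1,1)$ and $d\ge\lambda/C$. By Proposition 4, it suffices to bound $D/d$ independently of $\lambda$. We treat positive times; negative times are symmetric.

The rescaled path $Y^\lambda(\tau)=\lambda^{-1}x(\lambda^{3/2}\tau)$ has data $(X,V)$. It solves $\ddot Y^\lambda=\mathcal N(Y^\lambda)+g^\lambda$, where $\|g^\lambda\|_1\le C\lambda^{-1/2}$ by (18). By Gronwall's inequality, $Y^\lambda$ converges in $C^1_{\rm loc}$ to the Coulomb solution $Y$.

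By Lemma 5, the velocities of $Y$ have limits $V_i^+$. These limits are distinct. This is known [16], but here is a short proof. Suppose that a maximal group of at least two particles shares a limit. The other particles exert forces $O(\tau^{-2})$ on the group, while its internal distances are $o(\tau)$. Applying (17) to the group gives $\ddot S\ge\tau^{-2}$ for large $\tau$. Since $\dot S\to0$, we get $\dot S\le-1/\tau$. This contradicts $S\ge0$.

Let $\nu=\min_{i\ne j}|V_i^+-V_j^+|$. For large $T$, and then large $\lambda$,
$$|\dot Y^\lambda(T)-V^+|\le\nu/8,\qquad|Y^\lambda(T)-TV^+|\le\nu T/4.$$
For $\tau\ge T$, as long as $|\dot Y^\lambda-V^+|\le\nu/4$, all distances are at least $\nu\tau/2$. During that time
$$|\dot Y^\lambda-V^+|\le\nu/8+C/(\nu^2T)+\|g^\lambda\|_1<\nu/4.$$
So the bound holds for all $\tau\ge T$, and all distances are comparable to $\tau$. Together with convergence on $[0,T]$, this bounds $D/d$. ∎

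**Proof of Theorem 3(b).** Choose $\nu>0$ such that $|V|+\nu\le\kappa$ and
$$|X_i-X_j+t(V_i-V_j)|\ge4\nu(1+|t|)\qquad(i\ne j,\ t\in\mathbb R).$$
Let $\mathcal F=\{f\in\mathcal X(1,1):|f(t)|\le(\lambda+|t|)^{-3/2}\text{ for all }t\}$. For $f\in\mathcal F$, solve $a=f$ with the given data. For large $\lambda$ we have $|v-V|\le2\lambda^{-1/2}\le\nu$, and so
$$2\nu(\lambda+|t|)\le r_{ij}(t)\le C(\lambda+|t|).$$
By Lemma 1(b), (3) and (4), $|\mathcal A[x](t)|\le C(\lambda+|t|)^{-2}$ and $\operatorname{Lip}\mathcal A[x]\le C/\lambda$. Thus $f\mapsto\mathcal A[x]$ preserves $\mathcal F$ and has a fixed point. Proposition 4 gives uniqueness. ∎

## 7. Proof of Theorem 4

We construct a solution whose data lie in a plane but which leaves that plane. Its mirror image is then a second solution.

The mechanism is as follows. Particle 1 passes slightly above particle 2 and is deflected upward. Its advanced field moves particle 3 at earlier times. The advanced field of particle 3 lifts particle 1, earlier still, to exactly the height at which it passes particle 2.

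Fix $0<u<\min(\frac14,\frac\varepsilon2)$. For small $\eta>0$, take unit masses and
$$e_1=e_3=\eta^{1/2},\qquad e_2=\eta^{7/2}.$$
Thus $e_1e_3=\eta$ and $e_1e_2=e_2e_3=\eta^4$. In this section, constants $C$ do not depend on $\eta$. Write $x_i=(x_i^\parallel,y_i)\in\mathbb R^2\times\mathbb R$, and let a superscript $y$ denote the third component of a vector. Put
$$\beta_*=\sqrt{7/(15u)}.$$

### Step 1. A boundary value problem

Let
$$\mathcal F=\{f\in\mathcal X(\eta^{-3},A'):\|f\|_1\le\eta^{1/2}\},$$
with $A'$ chosen below. For $f\in\mathcal F$ and $\beta\in[\beta_*/2,2\beta_*]$, define $x$ by $a=f$ and the following conditions. At $t=0$,
$$x_1^\parallel=x_2^\parallel=0,\quad x_3^\parallel=(0,1),\qquad v_1^\parallel=0,\quad v_2^\parallel=(u,0),\quad v_3^\parallel=(\eta^{1/4},0).$$
The heights satisfy
$$\dot y_1(-3)=\dot y_2(-3)=\dot y_3(-3)=0,\qquad y_2(-3)=y_3(-3)=0,\qquad y_1(0)-y_2(0)=\beta\eta^3.\tag{19}$$

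Each velocity varies by at most $\eta^{1/2}$. Hence, for small $\eta$, $|v|\le2u$ and
$$Cr_{12}\ge\eta^3+|t|,\qquad Cr_{13}\ge1+\eta^{1/4}|t|,\qquad Cr_{23}\ge1+|t|.\tag{20}$$
In particular $e_ie_j/r_{ij}\le C\eta$. Estimates (3)–(5) give
$$|\mathcal A[x]|\le C\eta^{-2},\qquad\|\mathcal A[x]\|_1\le C\eta^{3/4},\qquad\operatorname{Lip}\mathcal A[x]\le C_\eta+C\eta A',$$
where $C_\eta$ does not depend on $A'$. Take $A'=2C_\eta$. Then $\mathcal A[x]\in\mathcal F$ for small $\eta$.

Let $\pi$ be the nearest-point projection onto $[\beta_*/2,2\beta_*]$. The continuous map
$$(f,\beta)\mapsto\big(\mathcal A[x],\ \pi(\beta-\eta^{-3}y_1(-3))\big)$$
has a fixed point. Its path is a global solution, and
$$y_1(-3)>0\ \Rightarrow\ \beta=\beta_*/2,\qquad y_1(-3)<0\ \Rightarrow\ \beta=2\beta_*.\tag{21}$$

We shall prove that, along any sequence of these fixed points with $\eta\to0$ and $\beta\to\beta_0$,
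$$\eta^{-3}y_1(-3)\to\beta_0-\beta_*^2/\beta_0.\tag{22}$$
Below, $O$ and $o$ are uniform on each bounded time interval.

### Step 2. First estimates and linearization

Write $a_i=\sum_ja_{ij}$ according to (2). By (20), all the terms containing $Q^\sigma$ have $L^1$ norm $O(\eta^{3/2})$. The remaining terms are $O(\eta)$ in $L^1_{\rm loc}$. With (19), this gives
$$a=O(\eta)\ \text{in }L^1_{\rm loc},\qquad y_i,\dot y_i=O(\eta).\tag{23}$$
Also $a_{23},a_{32}=O(\eta^4)$ in $L^1_{\rm loc}$. By (3) and (20),
$$\int_{-3}^0|t|\,(|a_{12}|+|a_{21}|)\,dt\le C\eta^4\log(1/\eta).\tag{24}$$
Since $\dot y_i(-3)=0$,
$$y_i(0)-y_i(-3)=\int_{-3}^0|t|\,\ddot y_i\,dt.\tag{25}$$
It follows that $y_2(0)=o(\eta^3)$, and hence $\eta^{-3}y_1(0)\to\beta_0$.

Now let $\{i,j\}=\{1,3\}$. Locally uniformly, $R\to1$, $n\to\pm(0,1,0)$ and $v_i,w\to0$. Moreover $s_{ij}^\sigma(t)\to t+\sigma$ in $C^1_{\rm loc}$.

By reflection symmetry, $(P^\sigma)^y$ vanishes when $n^y=v_i^y=w^y=0$. So do the entries of $Q^\sigma$ that map horizontal to vertical components. Taylor's formula and (1) therefore give
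$$(P^\sigma)^y=(1+o(1))n^y+(\sigma+o(1))w^y+o(1)v_i^y,$$
$$(Q^\sigma b)^y=-(1+o(1))b^y+O\big((|n^y|+|v_i^y|+|w^y|)|b|\big).$$
Here $n^y=(y_i(t)-y_j(s))/R$. Define
$$\mathcal K_{ij}g(t)=-\frac12\sum_\sigma(g-\sigma\dot g+\ddot g)(s_{ij}^\sigma(t)),\qquad\mathcal Kg(t)=-\frac12\sum_\sigma(g-\sigma\dot g+\ddot g)(t+\sigma).$$
We obtain
$$a_{ij}^y=\eta\,(y_i+\mathcal K_{ij}y_j+\mathcal R_{ij}),\tag{26}$$
$$|\mathcal R_{ij}|\le\sum_\sigma\Big[o(1)|\ddot y_j(s)|+\big(o(1)+C|a_j(s)|\big)\big(|y_i|+|\dot y_i|+|y_j(s)|+|\dot y_j(s)|\big)\Big].\tag{27}$$
By (23), $a_{13}^y$ and $a_{31}^y$ are $O(\eta^2)$ in $L^1_{\rm loc}$. Thus
$$\ddot y_3=O(\eta^2)\ \text{in }L^1_{\rm loc},\qquad y_3,\dot y_3=O(\eta^2).\tag{28}$$

We will use the following fact twice. If $g_\eta$ is bounded in $W^{2,1}_{\rm loc}$ and converges to $g$ in distributions, then $\mathcal K_{ij}g_\eta\to\mathcal Kg$ weakly as measures on bounded intervals, that is, against continuous compactly supported test functions. To see this, change variables from $t$ to $s_{ij}^\sigma(t)$. The transformed test functions converge uniformly.

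### Step 3. The deflection of particle 1

Put $t=\eta^3\tau$. For $i=1,2$, the paths $\eta^{-3}(x_i(\eta^3\tau)-x_2(0))$ converge in $C^1_{\rm loc}$ to $(0,0,\beta_0)$ and $(u\tau,0,0)$ respectively.

The advanced and retarded fields of a uniformly moving charge coincide. So the $P^\sigma$ part of $\eta^2a_{12}^y(\eta^3\tau)$ converges pointwise to
$$\frac{\gamma(u)\beta_0}{(\beta_0^2+\gamma(u)^2u^2\tau^2)^{3/2}}.$$
The integral of this function over $\mathbb R$ is $k:=2/(u\beta_0)$. By (20), the convergence is dominated by $C(1+|\tau|)^{-2}$. All other contributions to $\ddot y_1$ are $o(\eta)$ in $L^1_{\rm loc}$.

Hence $\ddot y_1/\eta\to k\delta_0$ weakly as measures, and $\ddot y_1/\eta\to0$ in $L^1_{\rm loc}(-\infty,0)$. Since $\dot y_1(-3)=0$ and $y_1(0)=O(\eta^3)$, we get
$$y_1/\eta\to k\,t_+\quad\text{locally uniformly},\qquad y_1/\eta\to0\quad\text{in }W^{2,1}_{\rm loc}(-\infty,0),$$
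where $t_+=\max(t,0)$.

### Step 4. The response of particle 3

By (23) and (26)–(28),
$$\ddot y_3/\eta^2=\mathcal K_{31}(y_1/\eta)+o(1)\quad\text{in }L^1_{\rm loc}.$$
With (19), this shows that $y_3/\eta^2\to0$ in $W^{2,1}_{\rm loc}(-\infty,-1)$. By (28) and the Arzelà–Ascoli theorem, $y_3/\eta^2$ converges locally uniformly to the solution $Y$ of $\ddot Y=\mathcal K(kt_+)$ that vanishes on $(-\infty,-1)$. Explicitly,
$$Y(t)=-\frac k2\Big[(t+1)-\frac{(t+1)^2}2+\frac{(t+1)^3}6\Big]\qquad(-1\le t\le1).$$
On $t<0$, with $\tau=t+2$, it follows that
$$\mathcal KY=\frac k4\Big[\delta(\tau)+\Big(\frac{\tau^3}6-\tau^2+3\tau-2\Big)\mathbf 1_{\tau>0}\Big].$$

The weight $|t|\mathbf 1_{[-3,0]}$ is continuous except at $-3$. Near $-3$, $\mathcal K_{13}(y_3/\eta^2)\to0$ in $L^1$. We may therefore pass to the limit:
$$\begin{aligned}
\int_{-3}^0|t|\,\mathcal K_{13}(y_3/\eta^2)\,dt&\to\frac k4\Big[2+\int_0^2(2-\tau)\Big(\frac{\tau^3}6-\tau^2+3\tau-2\Big)d\tau\Big]\\
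&=\frac k4\Big[2+\frac4{15}-\frac43+4-4\Big]=\frac{7k}{30}=\frac{\beta_*^2}{\beta_0}.
\end{aligned}\tag{29}$$

### Step 5. The effect on particle 1

Let $\mu=\int_{-3}^0|t||\ddot y_1|\,dt$. Since $\dot y_1(-3)=0$, on $[-3,0]$ we have
$$|t||\dot y_1(t)|\le\mu,\qquad |y_1(t)|\le|y_1(0)|+\int_{-3}^0|\dot y_1|\le C\eta^3+\mu.$$
Integrate $\ddot y_1=a_{12}^y+a_{13}^y$ against $|t|$ over $[-3,0]$, using (26) and (27). The contributions, estimated in absolute value, are as follows.

* The term $a_{12}^y$ contributes $o(\eta^3)$, by (24).
* The terms containing $y_1$ or $\dot y_1$ contribute at most $C\eta(\mu+\eta^3)$.
* The rest of $\eta\mathcal R_{13}$ contributes $o(\eta^3)$, by (23) and (28).
* The main term $\eta\mathcal K_{13}y_3$ contributes $O(\eta^3)$, by (28).

Thus $\mu\le C\eta\mu+C\eta^3$, so $\mu=O(\eta^3)$. Every contribution except the main term is therefore $o(\eta^3)$. By (29),
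$$\eta^{-3}\int_{-3}^0|t|\,\ddot y_1\,dt\to\beta_*^2/\beta_0.$$
Together with (25) and $\eta^{-3}y_1(0)\to\beta_0$, this proves (22).

### Step 6. Conclusion

The limit in (22) is negative for $\beta_0=\beta_*/2$ and positive for $\beta_0=2\beta_*$. Comparing with (21), we conclude that $y_1(-3)=0$ for all sufficiently small $\eta$.

By (19), all positions and velocities at time $-3$ then lie in the plane $y=0$, whereas $y_1(0)\ne y_2(0)$. The equations are invariant under the reflection $y\mapsto-y$. The reflected path is therefore a different global solution with the same positions and velocities at time $-3$.

Translate time by $3$. The bounds $|v|\le2u$ and $e_ie_j/r_{ij}\le C\eta$ from Step 1 complete the proof. ∎
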